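\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\M{\mathcal{M}}
\def\L{\mathcal{L}}
\def\K{\mathcal{K}}
\def\Z{\mathcal{Z}}
\def\g{\mathfrak{g}}
\def\p{\partial}
\def\ve{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tS{\widetilde{\Sigma}}
\def\qed{\hfill$\Box$\par\medskip}
\title{\bf On the Iversen Property for \\ Second-Order Algebraic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every solution of a second-order algebraic differential equation, however branched, can be continued analytically along paths arbitrarily close to any given path. The same proof shows that a rational function on a leaf of a foliation by curves of a projective threefold is constant or has dense image.
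\end{abstract}

\section{Introduction}\label{sec:intro}

For algebraic differential equations of order one, Painlev\'e \cite{Painleve} proved that the only movable singularities are poles and algebraic branch points (see also \cite{Loray}). In order three, Chazy's equation \cite{Chazy} has solutions that cannot leave a disc. Whether such a barrier can occur in order two is a question going back to Painlev\'e. In this order movable singularities may be transcendental, and branch points may accumulate at a finite point \cite{Smith}.

Smith \cite{Smith}, Shimomura \cite{Shimomura}, Filipuk and Halburd \cite{FH} and Kecker \cite{Kecker} controlled continuation along paths of finite length for special classes of equations. For general equations the strongest result known to us is due to Guillot \cite{Guillot}, extending Guillot and Rebelo \cite{GR}: if the equation is autonomous and a maximal solution is single-valued, then its domain has countable complement. We rule out barriers without either assumption, on every sheet of every solution.

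Let $T\subset\C$ be a domain and $\M$ its field of meromorphic functions. Let $\varphi$ be a holomorphic germ at $z_0\in T$ satisfying
\[
P(\varphi,\varphi',\varphi'')=0,
\]
where $P$ is a nonzero polynomial with coefficients in $\M$. Let $\pi:\mathcal R\to T$ be the Riemann surface of all germs obtained from $\varphi$ by continuation in $T$.

\begin{theorem}\label{thm1}
For every domain $D\subset T$, each component of $\pi^{-1}(D)$ has dense image in $D$. Hence, for every path $\gamma$ in $T$ starting at $z_0$ and every $\eta>0$, the germ $\varphi$ can be continued along some path $\gamma_1$ from $z_0$ with $|\gamma_1-\gamma|<\eta$.
\end{theorem}

The second assertion follows from the first by covering $\gamma$ with a chain of small discs. It is called the {\sl Iversen property}, and Sto\"{\i}low \cite{Stoilow} established it for implicit functions defined by entire relations. It says more than the absence of natural boundaries for single-valued branches, since it also excludes barriers that are approached through infinitely many sheets. A geometric counterpart is the following.

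\begin{theorem}\label{thm2}
Let $L$ be a leaf of a singular holomorphic foliation by curves on a projective threefold, and let $z$ be a rational function regular at some point of $L$. Then $z|_L$ is constant or has dense image in $\mathbb P^1$.
\end{theorem}

Chazy's equation shows that Theorem \ref{thm1} fails in order three and Theorem \ref{thm2} in dimension four. We prove both theorems on a suitable model of the phase space.

\medskip\noindent
{\bf $\bullet$ Prepared families}. Let $z:M\to\Delta$ be a proper holomorphic submersion from a smooth threefold onto a disc. Let $M$ carry a foliation by curves, with local generators $Y$ such that $Yz\not\equiv0$. We call the family {\sl prepared} if:
\begin{itemize}
\item[(P1)] The divisor of $Yz$ has simple normal crossings relative to $\Delta$. Each of its components is invariant or everywhere transversal to $Y$.
\item[(P2)] The zeros of $Y$ form finitely many disjoint sections. Along each section, each of the two normal eigenvalues of $Y$ is zero-free or identically zero. They are not both zero, and their ratio is not a positive rational constant.
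\end{itemize}
Let $V$ be the union of the invariant components in (P1). It contains all zeros of $Y$, and the leaves in it are the vertical leaves in the sense of Okamoto \cite{Okamoto}. On every other leaf $z$ is nonconstant.

\medskip\noindent
{\bf $\bullet$ Plan of the argument}. Suppose that a leaf is confined to $\Re z<0$. We maximize $\Re z$ on its closure, with a small logarithmic penalty for approaching $V$, and rescale at the maximum. The affine structures induced on the vertical leaves, which are also the main tool of \cite{GR,Guillot}, force part of $V$ to look to first order like a fibre of a fibration. On a branched cover we measure its deviation from a true fibre by an obstruction of the kind introduced by Ueda \cite{Ueda}. The maximum principle and the residue theorem then give opposite signs to the same period integral.

\begin{theorem}\label{thm3}
Let $F$ be a finitely generated differential extension of $\M$ of transcendence degree two. There is a closed discrete set $T_0\subset T$ such that, over a small disc about any point of $T\setminus T_0$, the differential system defined by $F$ is birationally equivalent to a disjoint union of prepared families.
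\end{theorem}

\begin{theorem}\label{thm4}
In a prepared family, every leaf outside $V$ has dense image in $\Delta$.
\end{theorem}

To deduce Theorem \ref{thm1}, let $F$ be the differential field generated over $\M$ by $\varphi$. It is finitely generated, of transcendence degree at most two. If the degree is smaller, add unknowns satisfying $c'=0$ and give them general values.

Suppose that a component $\mathcal U$ of $\pi^{-1}(D)$ has non-dense image. The boundary of $\overline{\pi(\mathcal U)}$ separates $D$, so it has a point in $D\setminus T_0$. Take a small disc $\Delta\subset D$ about this point. A germ of $\mathcal U$ over $\Delta$ determines a leaf $L\not\subset V$ of a prepared family, and $\varphi$ extends meromorphically to $L$. Off a discrete subset, $L$ consists of continuations of that germ within $\Delta$. Thus $z(L)\subset\overline{\pi(\mathcal U)}$, contrary to Theorem \ref{thm4}.

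For Theorem \ref{thm2}, take $T=\C$ and apply the same argument to the tuple of affine coordinates along $L$, regarded as germs of functions of $z$. We prove Theorem \ref{thm3} in \S\ref{sec:model}, and Theorem \ref{thm4} in \S\ref{sec:ext} and \S\ref{sec:fibre}.

\section{Construction of Models}\label{sec:model}

Steps 1--4 prove Theorem \ref{thm3}. This is a version of Seidenberg's theorem \cite{Seidenberg} for derivations acting nontrivially on the ground field, and we obtain it by the usual Newton polygon method. Steps 5--8 attach auxiliary data to a prepared family. In those steps we shrink $\Delta$ about its centre whenever convenient.

\medskip
{\bf 1.} Each factor of $F\otimes_\M\overline\M$ is the function field of a smooth projective surface over $\overline\M$, with a derivation $\p$ extending $d/dz$. After blowups, the poles of $\p$ lie in a simple normal crossing divisor $E$. We add all later exceptional curves to $E$.

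Take parameters $(x,y)$ adapted to $E$, and let $\p_z$ be the extension of $d/dz$ that kills them. Let $f$ be the least monomial for which $\mathcal Y=f\p$ is regular and tangent to $E$. Call the point {\sl elementary} if $\mathcal Y$ is nonzero there or has non-nilpotent linear part.

At a corner of $E$ we have $\mathcal Y=f\p_z+Ax\p_x+By\p_y$, and the point is elementary if one of $f,A,B$ is a unit. At a smooth point of $E=\{x=0\}$ we have $\mathcal Y=x^m\p_z+Ax\p_x+B\p_y$. If $m\ge1$, put
\[
r=\min\{\operatorname{ord}A(0,y),\ \operatorname{ord}B(0,y)-1\}<\infty.
\]
Such a point is non-elementary exactly when $m\ge1$ and $r\ge1$. There are finitely many non-elementary points.

\medskip
{\bf 2.} At a non-elementary point, expand $\mathcal Y$ in the frame $\p_z,x\p_x,y\p_y$ and form the Newton polygon of the three coefficients together. Perform toric blowups in $(x,y)$ until the fan refines the normal fan of the polygon. They leave $\p_z$ unchanged and act on the other two fields by constant matrices. At each new corner one vertex dominates, so that corner is elementary.

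If we started at a smooth point of $E$, the support contains $(0,r)$ and $(m,0)$, and its ordinates are at least $-1$. At the point where the strict transform of $\{y=0\}$ meets $E$, the dominating vertex therefore has ordinate $0$ or $-1$. This point is elementary too.

\medskip
{\bf 3.} Still starting at a smooth point of $E$, consider the new curve $\{x_1=0\}$ along which $x$ and $y$ have coprime orders $q$ and $p$. Its coordinate is $y_1=y^q/x^p$. If the corresponding face contains $(m,0)$, the curve has no non-elementary point. Otherwise the initial form of $\mathcal Y$ is a monomial times
\[
A_1(y_1)x_1\p_{x_1}+B_1(y_1)y_1\p_{y_1},
\]
with polynomials of degree at most $(r+1)/q$. If $B_1=0$, the face has no point of ordinate $-1$, and $\deg A_1\le r/q$.

At a point $y_1=c\ne0$ we replace $y_1$ by $y_1-c$. This adds to the coefficient of $\p_{y_1}$ a multiple of the coefficient of $\p_z$, which vanishes on the curve. The new invariant thus satisfies $r'\le r$. Equality requires that $q=1$ and that the face contain $(0,r)$, and then $m'=m-pr<m$. So $(r,m)$ decreases lexicographically, and eventually all points are elementary.

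\medskip
{\bf 4.} Let $Y$ be $\mathcal Y$ divided by the common factor of its ordinary coefficients. Along a non-invariant component $\{x=0\}$ of $E$ we have $\mathcal Y=xY$, so $Yx$ is zero-free there. At a zero of $Y$ we have $Y=\mathcal Y$.

Blowing up a zero with distinct eigenvalues $(\lambda_1,\lambda_2)$ produces two zeros, with eigenvalues $(\lambda_1,\lambda_2-\lambda_1)$ and $(\lambda_1-\lambda_2,\lambda_2)$. A positive rational ratio is thereby reduced to $1$. One further blowup gives a transversal curve if the linear part is scalar, and a zero with eigenvalues $(\lambda_1,0)$ if it is not.

All these data are defined over a finite extension of $\M$. They specialize to prepared families away from the zeros and poles of finitely many nonzero elements of $\M$. Theorem \ref{thm3} follows.

\medskip
{\bf 5.} Now consider a prepared family. We use the same letter for a component $C$ of $V$ and for its fibres. Let $C^\circ$ be $C$ minus the zeros of $Y$, and let $b\ge1$ be the order of $Yz$ along $C$. Transversals to $C^\circ$ have coordinates $(z,w)$ with $C=\{w=0\}$. Holonomy along a path in $C^\circ$ has the form
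\begin{equation}\label{eqn:hol}
(z,w)\mapsto\bigl(z+O(w^b),\ \mu(z)w+O(w^2)\bigr).
\end{equation}
We call $\mu$ its multiplier.

At a zero $p\in C=\{y=0\}$ of $Y$ we have $Yz=x^ay^b\cdot(\text{unit})$, where $\{x=0\}\subset V$ if $a>0$. Let $\lambda_1$ be the eigenvalue along $C$, and put $\lambda=\lambda_2/\lambda_1$ if $\lambda_1\ne0$. A small loop about $p$ then has multiplier $\exp(2\pi i\lambda)$. We single out three types of zeros. As a point of $C$, we call $p$
\begin{itemize}
\item an {\sl exit} if $\lambda_1=0$, or if $\lambda$ is a negative constant and $a=0$;
\item a {\sl neck} if $\lambda$ is a negative constant and $a>0$;
\item a {\sl saddle-node} if $\lambda\equiv0$. It is {\sl free} if $a=0$ and {\sl bound} if $a>0$.
\end{itemize}
At a neck, multiplying $Y$ and $y$ by units and scaling, we arrange that
\begin{equation}\label{eqn:neck}
Yx=x,\qquad Yy=(\lambda+O(xy))\,y
\end{equation}
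near the closed unit bidisc. This takes one quadrature on each axis. To {\sl cross} the neck is to follow $Y$ from $\{x=1\}$ to $\{y=1\}$, for a time with bounded imaginary part. At a saddle-node we similarly arrange that $Yx=x+O(y)$ and $Yy=O(y^2)$.

\medskip
{\bf 6.} A {\sl chain} $\Sigma$ is a maximal union of components of $V$ connected through necks. It may branch and contain cycles. {\sl Weights} for $\Sigma$ are numbers $\nu_C>0$ such that $\nu_{C'}=-\lambda\nu_C$ at each neck from $C$ to $C'$. An {\sl itinerary} is a sequence of paths in the curves $C^\circ$, alternating with crossings of necks.

Given weights, let $\Lambda$ be the group of functions of $z$ generated by the $\nu_C$ and by the sums $\frac1{2\pi i}\sum\nu_C\log\mu$ along closed itineraries. It is finitely generated. We say that $\Sigma$ is {\sl of fibre type} if it has no exit and has weights for which $\Lambda\subset\Q$.

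In that case every $\lambda$ on $\Sigma$ is a rational constant, so by (P2) every zero on $\Sigma$ is a neck or a saddle-node. The second branch of $V$ at a bound saddle-node has an exit, so it does not belong to $\Sigma$.

\medskip
{\bf 7.} Let $\Sigma$ be of fibre type, with weights scaled so that $\Lambda\subset\mathbb Z$. Transporting $w^{\nu_C}$ by the multipliers, and using the forms in step 5, we obtain local equations $v$ of $\sum\nu_CC$. They satisfy $Yv/v=0$ on $\Sigma$, and their quotients equal $1$ on $\Sigma$.

Let $N$ be a common multiple of the weights. The branched covers $u^N=v$ glue by means of the principal $N$-th roots of these quotients. After normalization the divisor $u=0$ is reduced, and the only singularities have the form $xy=u^l$ and lie over necks. We resolve them minimally, as in semistable reduction. The logarithmic field $Y$ lifts.

Let $\tS$ be a connected component of $\{u=0\}$. It is a family of nodal curves, and at a node we may assume that $u=xy$ and $Yx=x$. The other zeros of $Y$ on $\tS$ are saddle-nodes, with coordinates $(x,u,z)$. At a bound one we take $Yx=x$. At a free one, successive substitutions $x\mapsto x+c(z)u^l$ and division of $Y$ by a unit give $Yx=x$ modulo any prescribed power of $u$.

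\medskip
{\bf 8.} On each component $C$ of $\tS$, mark the zeros of $Y$ and one further point. Cover $\tS$ by small polydiscs $B_p$ about the marked points and by neighbourhoods $B_C$ of the components minus smaller discs. We take $B_C$ Stein, since a Stein subvariety has a Stein neighbourhood \cite{Siu}.

Let $k$ be the least order of $Yz$ along a component of $\tS$. Let $j\le k$ be the largest integer for which $\tS$ has equations $u_B$ in these charts satisfying
\[
Yu_B=O(u^{j+1}),\qquad u_p=u_C(1+f_pu_C^j)\quad\text{with $f_p$ holomorphic}.
\]
By step 7 and Cartan's Theorem B we have $j\ge1$. Along the leaves write
\[
dz=u_B^k\,\omega_B,\qquad d\log u_B=u_B^j\,\alpha_B.
\]
On each fibre of $\tS$ the $\omega_B$ glue to a meromorphic form $\omega\not\equiv0$, while $\alpha_p-\alpha_C=df_p$. Choose cut-off functions $\chi_p$ supported in $B_p$ and equal to $1$ near the smaller discs. Then $\alpha=\alpha_C+\sum_pd(\chi_pf_p)$ is a closed form on $C^\circ$, equal to $\alpha_p$ near $p$.

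Both $\omega$ and $\alpha$ have at most simple poles, at the zeros of $Y$. Their residues on the two branches of a node are opposite, and $\omega$ has no pole at a bound saddle-node.

At a saddle-node $p$ take $Yx=x+O(u^{j+1})$. Let $R_p(z,u)$ and $S_p(z,u)$ be the Taylor polynomials of degree $j$ in $u$ of $u^{-k}Yz|_{x=0}$ and $u^{-j-1}Yu|_{x=0}$. Their constant terms are the residues of $\omega$ and $\alpha$ at $p$.

\begin{lemma}\label{lem:res}
Suppose that $j<k$.

{\rm(i)} Some period of $\alpha$ is not identically zero in $z$. It is taken over a loop in some $C^\circ$ or, if all those periods vanish, over a cycle through nodes.

{\rm(ii)} If $\alpha$ has no residues at the nodes, then, summing over the saddle-nodes,
\[
\sum_pR_p\equiv\frac{k\,u^j}{2\pi i}\int_{\tS}\alpha\wedge\omega,\qquad
\sum_pS_p\equiv0\pmod{u^{j+1}}.
\]
\end{lemma}
{\it Proof}. (i) Otherwise the $\alpha_B$ have holomorphic primitives $\psi_B$ on $\tS\cap B$ with $\psi_p-\psi_C=f_p$. Extend them to $B$. The equations $u_B\exp(-u_B^j\psi_B)$ contradict the maximality of $j$.

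(ii) Lift $\omega_C$ to a holomorphic $1$-form on $B_C$, and $\omega_p$ to $u^{-k}Yz\,dx/Yx$. Modulo $u^{j+1}$, the field $Y$ is tangent to the level curves of $(z,u_B)$, and $u_p$ equals $u_C$. So, modulo $u^{j+1}$, the integral $\oint_p$ over a positive circuit about $p$ in a level curve depends neither on the lift nor on which of $u_p,u_C$ is fixed. Cauchy's theorem on a level curve in $B_C$ gives
\[
0=\sum_{p\in C}\oint_p\omega_C\equiv\sum_{p\in C}\oint_p\omega_p+ku^j\sum_{p\in C}\oint_pf_p\,\omega.
\]
By Stokes' theorem the last sum is $-\int_C\alpha\wedge\omega$. Likewise $\sum_{p\in C}\oint_p\alpha_p\equiv0$, because $\alpha_p-\alpha_C$ is the leafwise differential of the holomorphic function $(u_C^{-j}-u_p^{-j})/j$.

Now sum over $C$. A regular marked point contributes nothing, and a saddle-node contributes $2\pi iR_p$ or $2\pi iS_p$. On the annulus $xy=u$ at a node we have
\[
\frac{dy}{Yy}=\Bigl(1-\frac{Yu}{u}\Bigr)^{-1}\frac{dx}{x},
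\]
and the two circuits have opposite orientations. By hypothesis $u^{-j-1}Yu$ vanishes at the node, so the two contributions cancel modulo $u^{j+1}$. \qed

\section{Extremal Points}\label{sec:ext}

We begin the proof of Theorem \ref{thm4}. Suppose that $L\not\subset V$ is a leaf and that $\Z=\overline{z(L)}$ is not all of $\Delta$. As $z(L)$ is open, $\p\Z$ separates every disc that it meets. Carry out steps 5--8, for all chains, over a small disc centred on $\p\Z$.

For each component $C$ of $V$ or of a cover $\tS$, fix a transversal and finitely many generators of $\pi_1(C^\circ)$, including the small loops about the zeros of $Y$. Call a holonomy map {\sl listed} if it belongs to a generator, to its $b$-th power, or to a commutator of two generators. Consider the following finitely many functions of $z$:
\begin{itemize}
\item the ratios $\lambda$, the functions $\frac1{2\pi i}\log\mu$ of the generators, and generators of each group $\Lambda$ under each normalization $\nu_C=1$;
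\item the leading coefficients in $w$ of $g^*z-z$ and $\log(g^*w/w)$, for listed $g$;
\item the periods chosen in Lemma \ref{lem:res}(i);
\item the leading coefficients in $u$ of $R_p$, of $S_p$ and, at bound saddle-nodes, of $Yu|_{x=0}$.
\end{itemize}

There is a point of $\p\Z$, touched by a disc outside $\Z$, at which no nonconstant function $q$ in this list has a rational value. Indeed, if $\p\Z\not\subset\{\Im q=0\}$, we shrink $\Delta$ about a point of $\p\Z$ so that $\Im q$ has no zero. If this works for every $q$, we take a point of $\Z$ nearest to a suitable exterior point. If it fails for some $q$, then after shrinking $\p\Z$ is a smooth analytic arc, and we need only avoid countably many of its points.

A M\"obius transformation sends this point to $0$ and a smaller tangent disc to the right half-plane. We work over a small closed disc about $0$, in which $\Z\subset\{\Re z<0\}\cup\{0\}$. Let $\L$ be the closure of $L$ in $M\setminus V$. It is a union of leaves, so its projection is open, and $\Re z<0$ on $\L$.

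From now on, limits of sequences are taken along a fixed non-principal ultrafilter. This only serves to avoid repeated passage to subsequences.

\medskip
We shall twice use the following rescaling. Given points $(z_n,w_n)\to(0,0)$ on a transversal and scales $\sigma_n\to0$, put
\[
Z=(z-z_n)/\sigma_n,\qquad \xi=\log(w/w_n),\qquad W=\exp\xi.
\]
Let $\K\subset\C^2_{(Z,\xi)}$ be the closed set of limits of points of $\L$. Let $\g$ be the set of entire vector fields whose local real flow preserves $\K$. By the product formulas for the flows of a sum and of a bracket, $\g$ is a real Lie algebra.

If following the leaves produces maps $\mathrm{id}+\tau_n(v+o(1))$, locally uniformly, with $0<\tau_n\to0$, then $v\in\g$. To see this, iterate the maps and their inverses $O(1/\tau_n)$ times. In particular, if $|w_n|^b/\sigma_n\to0$, each listed map $g\ne\mathrm{id}$ with multiplier $1$ gives a nonzero element of $\g$ of the form
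\begin{equation}\label{eqn:bin}
c_1W^m\p_Z+c_2W^{m'}\p_\xi,\qquad m,m'\ge1,\quad m>m'\ \text{if}\ c_1c_2\ne0.
\end{equation}
The last condition holds because $\sigma_n\to0$. We call such a field {\sl binomial}.

\medskip
Let $\rho$ be the norm of the canonical section of the invariant part of the divisor of $Yz$, for a metric that is flat near the zeros of $Y$. Then $|Yz|=O(\rho)$, and $|Yz|\asymp\rho$ near those zeros.

Suppose that points $m_n\in\L$ tend to a point of $C^\circ$ over $z=0$. Lifting paths to their leaves, we obtain a nonconstant holomorphic function
\[
\mathcal D=\lim\,(z-z(m_n))/\rho(m_n)
\]
on the universal cover of $C^\circ$. By \eqref{eqn:hol} it has affine monodromy, with linear parts $\mu(0)^b$. It is the developing map of the affine structure considered in \cite{GR}.

\begin{lemma}\label{lem:ext}
There are numbers $\ve_n\to0$ and points $m_n\in\L$, tending to a point of some $C_0^\circ$ over $z=0$, with the following properties. With $z_n=z(m_n)$ and $\rho_n=\rho(m_n)$, we have $\rho_n/\ve_n\to0$ and
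\begin{equation}\label{eqn:max}
\Re(z-z_n)/\ve_n+\log(\rho/\rho_n)\le0\qquad\text{on }\L.
\end{equation}
\end{lemma}
{\it Proof}. The function $\Re z+\ve\log\rho$ attains a maximum on $\L$, and the maximum tends to $0$ with $\ve$. So the maximum points $m_\ve$ satisfy $z_\ve\to0$, and hence $\rho_\ve\to0$.

In a fixed closed polydisc about a zero of $Y$ the function is harmonic on leaves. It is therefore constant on the local leaf through an interior maximum point. Thus, among the maximum points in the polydisc, one with $|x|^2+|y|^2+|z|^2$ largest lies on the boundary. We may consequently keep $m_\ve$ away from the zeros of $Y$.

It remains to exclude that $\ve\le c\rho_\ve$ for all small $\ve$. Comparing the maxima for $\ve$ and $\ve/2$ gives $\rho_{\ve/2}\le\rho_\ve$, and we would have
\[
\Re z_{\ve/2}-\Re z_\ve\le\ve\log(\rho_\ve/\rho_{\ve/2})\le2c(\rho_\ve-\rho_{\ve/2}).
\]
Summing gives $-\Re z_\ve\le2c\rho_\ve$. So some developing map satisfies $\Re\mathcal D\le2c$.

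The distance from $\mathcal D$ to the boundary of the convex hull of its image is then positive and superharmonic, and monodromy multiplies it by constants. Its logarithm $\psi$ has single-valued differential on $C^\circ$ and satisfies $\nabla^2\psi\le-|\nabla\psi|^2$. Integration by parts gives
\[
\int\chi^2|\nabla\psi|^2\le4\int|\nabla\chi|^2
\]
for every test function $\chi$ on $C^\circ$. Logarithmic cut-offs at the punctures make the right side arbitrarily small. Hence $\psi$ is constant, which is impossible because $\mathcal D$ is open. \qed

Put $h_n=\log(1/\rho_n)$. A {\sl visit} to $C$ of {\sl depth} $\ell>0$ is a sequence in $\L$ that tends to a point of $C^\circ$ and satisfies $z-z_n=O(\ve_n)$ and $\rho\asymp\rho_n^\ell$. By \eqref{eqn:max} we always have $\ell\ge1$. A visit can be moved along any path in $C^\circ$, which changes $z$ by $O(\rho_n)$.

\begin{lemma}\label{lem:visit}
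A visited component has no exit. Crossing a neck from a visit multiplies the exponent $\ell$ by $a/(b|\lambda|)$. It changes $z$ by $O(h_n\rho_n)$ if $\ell=1$ and $a+b\lambda=0$, and by $O(\rho_n)$ otherwise.
\end{lemma}
{\it Proof}. Consider a real orbit of $\pm Y$, starting from a visit, along which $\log\rho$ increases at a rate bounded below. If $\rho$ reaches $c\rho_n$, then $z$ has moved by $O(c\rho_n)=o(\ve_n)$. For large fixed $c$ this contradicts \eqref{eqn:max}. So $\rho=O(\rho_n)$ along such an orbit, and $z$ moves by $O(\rho_n)$.

At a neck, \eqref{eqn:neck} gives $x=\exp s$ and $y=y_0\exp(\lambda s+o(1))$ throughout the crossing, which lasts a time $O(h_n)$. Thus $\rho$ varies like $\exp((a+b\lambda)\Re s)$, and the crossing ends with $|x|\asymp|y_0|^{1/|\lambda|}$. The assertions on necks follow, using the first paragraph when $a+b\lambda<0$.

At an exit, normalize $Y$ so that $Yy=y$, and write $Yx=G(x,z)+O(y)$. Here $G$ has an attracting zero at $x=0$, or a multiple zero whose multiplicity is constant by (P2). Given small $\eta>0$, there is an open set in $C^\circ$ whose forward orbits stay in $|x|\le\eta$ for all small $z$. Move the visit there.

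Since $\Re\p_xG\le1/2$, Gronwall's inequality keeps the orbit within $O(|y|)$ of an orbit on $C$ until $|y|=\eta$. This takes a time $O(h_n)$. If $a>0$, then $\lambda_1=0$ and $Yx/x=O(\eta)$. In every case $\log\rho$ increases at rate at least $1/2$, and finally $\rho\ge\rho_n^{1/2}$ if $\eta$ is small. This contradicts the first paragraph. \qed

Consider a visit of depth $1$ to $C$, and normalize its developing map by $\rho_n$. By \eqref{eqn:max}, the limit of $\rho/\rho_n$ is bounded on the universal cover of $C^\circ$. So all multipliers satisfy $|\mu(0)|=1$, and near each zero of $Y$,
\[
d\mathcal D=(c+O(x))\,x^{\delta}\,\frac{dx}{x},\qquad c\ne0,\quad \delta=a+b\lambda(0)\ge0.
\]
We call the zero a {\sl cylinder} if $\delta=0$. Then $\lambda$ is constant by the choice of the origin, so a cylinder is a neck or a free saddle-node.

\begin{lemma}\label{lem:cyl}
Let $\kappa=\lim h_n\rho_n/\ve_n\in[0,\infty]$. If $\kappa>0$, no component visited at depth $1$ has a cylinder.
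\end{lemma}
{\it Proof}. Let $c$ be the residue of a branch of $d\mathcal D$ at a cylinder. Follow $Y$, normalized as in step 5, for the time $s\ve_n/\rho_n=O(h_n)$, where $\Re s<0$. This is possible for $-\Re s<\kappa/a$ at a neck, and without restriction at a saddle-node. Meanwhile $x^ay^b$ changes by a factor $1+o(1)$, and $z$ changes by $\ve_n(cs+o(1))$. By \eqref{eqn:max}, $\Re(cs)$ is bounded above. Hence $c$ is real, and $c>0$ if the cylinder is a saddle-node or if $\kappa=\infty$.

This holds for every branch, so $d\mathcal D$ is single-valued up to sign. If it is single-valued, its residues sum to zero. If not, each residue occurs with both signs. In either case $\kappa<\infty$, some cylinder is a neck, and we can choose branches at the cylindrical necks $e$ of $C$ so that $\sum_ec_e\le0$.

Crossing $e$ along the chosen branch gives a new visit of depth $1$, which we call a successor. The quantity $X=\lim\Re(z-z_n)/\ve_n$ changes by $-\kappa c_e/a_e$, where $a_e$ is the order of $Yz$ along the component entered.

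Consider the finite graph of components reached in this way. On each of them, $|d\mathcal D|$ is a multiple, by a factor $J>0$ depending on the visit, of a fixed flat metric. If $\bar e$ denotes the reverse of $e$, the residues on the two sides of a crossing satisfy $|c_e|/a_e=|c_{\bar e}|/a_{\bar e}$. So crossing $e$ adds to $\log J$ a constant $d_e=-d_{\bar e}$. By solving the Poisson equation on the graph, with conductances $a_ea_{\bar e}$, we rescale the fixed metrics so that $\sum_ea_ed_e=0$ at each vertex.

The function $\Psi=X+\log J$ of a visit is bounded above by \eqref{eqn:max}. Its values $\Psi_e$ at the successors satisfy
\[
\sum_ea_e(\Psi_e-\Psi)=-\kappa\sum_ec_e\ge0.
\]
Among the iterated successors of our visit, choose a sequence on which $\Psi$ tends to its supremum. All increments of $\Psi$ within any fixed number of further crossings then tend to $0$. At those crossings $\kappa|c_e|/a_e\to|d_e|$, and the left side is a fixed positive multiple of $J$.

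If all $d_e$ vanish, $J$ is constant and this is absurd. Otherwise the graph has a closed path with all $d_e>0$. Go twice round it. At the two crossings of one of its edges, the values of $J$ have the same positive limit, although their ratio is a constant greater than $1$. This is again absurd. \qed

\begin{lemma}\label{lem:type}
The chain $\Sigma$ containing $C_0$ is of fibre type.
\end{lemma}
{\it Proof}. By Lemmas \ref{lem:visit} and \ref{lem:cyl}, a visit to $C_0$ can be moved along any itinerary with a change $o(\ve_n)$ in $z$. In particular $\Sigma$ has no exit. A closed itinerary multiplies the depth by $\prod|\lambda|^{-1}$. Neither it nor its reverse can lower the depth $1$, so this product is $1$. Thus $\Sigma$ has weights, and we take $\nu_{C_0}=1$.

Rescale at the points $m_n$ with $\sigma_n=\ve_n$. Then $0\in\K$, and $\Re(Z+b\xi)\le0$ on $\K$ by \eqref{eqn:max}. Holonomy identifies the limit sets on different transversals to $C_0^\circ$. A crossing preserves $\nu_{C'}\log x+\nu_C\log y$ up to $o(1)$, for every branch of the logarithms. Hence $\K$ is invariant under translation of $\xi$ by $2\pi i\Lambda(0)$, and so $\Lambda(0)\subset\R$. If $\Lambda(0)\subset\Q$, then $\Lambda\subset\Q$ by the choice of the origin, as required.

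Otherwise $\Lambda(0)$ is dense in $\R$, and $\K$ contains $\{0\}\times i\R$. These are maximum points of $\Re(Z+b\xi)$. A binomial field in $\g$ would satisfy $\Re(c_1W^m+bc_2W^{m'})=0$ for $|W|=1$, which is impossible. So every listed map of $C_0$ with multiplier $1$ is the identity.

It follows that the monodromy of $\mathcal D$ is abelian. If it consists of translations, each generator $g$ has $\mu(0)^b=1$. Then $\mu^b\equiv1$ and $g^b=\mathrm{id}$, so the translations are zero. In every case the monodromy has a fixed point $c$, and therefore $C_0$ has no cylinder. Now $|\mathcal D-c|$ is single-valued, bounded and subharmonic on $C_0^\circ$. It must be constant, a contradiction. \qed

\section{Chains of Fibre Type}\label{sec:fibre}

Pull $\L$ back to the cover of step 7, and choose $\tS$ so that $\L$ accumulates on it at a regular point over $z=0$. We discard the sequences of \S\ref{sec:ext} and solve a second extremal problem.

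Take a compact transversal at this point and disjoint closed polydiscs about the free saddle-nodes, each with its function $u=u_B$. For a sequence $\ve_n\to0$, maximize $\Re z+\ve_n\log|u|$ over the points of $\L$ in these sets. As in Lemma \ref{lem:ext}, the maximum points have coordinates $(z_n,u_n)\to(0,0)$ and may be kept away from the zeros of $Y$. Multiplying all $u_B$ by one constant, we assume that $\arg u_n\to0$. Put
\[
\sigma_n=\max\{\ve_n,|u_n|^{k-1/2}\},\quad A_n=\frac{|u_n|^k}{\sigma_n},\quad B_n=|u_n|^j,\quad h_n=\log\frac1{|u_n|},
\]
\[
\theta=\lim\ve_n/\sigma_n\in[0,1],\qquad t=\lim B_n/A_n\in[0,\infty].
\]
Note that $t>0$ implies $\theta=1$ and $j<k$. From now on $\omega$ and $\alpha$ are taken at $z=0$.

Rescale with $Z=(z-z_n)/\sigma_n$ and $\xi=\log(u/u_n)$. A loop $\gamma$ in a component changes $(Z,\xi)$ by
\begin{equation}\label{eqn:loop}
\Bigl(A_nW^k\bigl(\textstyle\int_\gamma\omega+o(1)\bigr),\ B_nW^j\bigl(\int_\gamma\alpha+o(1)\bigr)\Bigr).
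\end{equation}
Crossing a node $e$ takes the time $-h_n+O(1)$, during which $\int(|x|+|y|)\,|ds|$ is bounded. It therefore changes $(Z,\xi)$ by
\begin{equation}\label{eqn:cross}
-h_n\Bigl(A_nW^k(\omega_e+o(1)),\ B_nW^j(\alpha_e+o(1))\Bigr),
\end{equation}
where $\omega_e$ and $\alpha_e$ are the residues on the component being left. If one of the two forms has no residues at the nodes, its entry in \eqref{eqn:loop} remains valid for cycles through nodes.

All these changes tend to $0$, so $\K$ is the same on every transversal. It contains $0$, and
\begin{equation}\label{eqn:max2}
\Re(Z+\theta\xi)\le0
\end{equation}
holds on $\K$ and for limits of points of $\L$ in the free polydiscs. Consequently
\begin{equation}\label{eqn:tan}
\Re\,v(Z+\theta\xi)=0\quad\text{at the origin, for every }v\in\g.
\end{equation}
We call a nonzero field $cW^l\p_\xi$ with $l\ge1$ {\sl pure}.

\begin{lemma}\label{lem:sn}
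{\rm(i)} At a free saddle-node $p$, evaluate $R_p$ and $S_p$ at $(z_n,u_n)$ and put
\[
\Theta_n=u_n^kR_p/\sigma_n+\theta u_n^jS_p,\qquad H_n=A_n|R_p|+B_n|S_p|.
\]
Suppose that $(A_n+B_n)|u_n|^{j+1}=o(H_n)$, and that $\theta>0$ or $\omega$ has a pole at $p$. Then $\lim\Theta_n/H_n$ is a positive real number.

{\rm(ii)} If there is a bound saddle-node, $\g$ contains a pure field.
\end{lemma}
{\it Proof}. (i) Start near $p$ at points of $\L$ with $(Z,\xi)\to0$, and follow $Y$ for the time $-(j+1)h_n$. This changes $(Z,\xi)$ by $o(1)$ and makes $x=O(u^{j+1})$. The last estimate persists along any ray of times with negative real part.

After time is rescaled by $H_n$, the motion of $(Z,\xi)$ converges to the orbit through $0$ of a binomial field. Along this orbit $G(s)=Z+\theta\xi$ is nonconstant, by \eqref{eqn:bin} and the last hypothesis. We have $G(0)=0$, and $\Re G\le0$ on a left half-disc by \eqref{eqn:max2}. This forces $G'(0)>0$, and $G'(0)=\lim\Theta_n/H_n$.

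(ii) Here $Yx=x$, $Yz=O(xu^k)$ and $Yu/u=c(z)u^l+O(u^{l+1})+O(x)$, with $c(0)\ne0$. Follow $Y$ until $|x|=|u_n|^{l+1}$, then for an imaginary time of order $|u_n|^{-l}$, and then back to the transversal. The first and last stages change $(Z,\xi)$ by $o(1)$. The middle stage converges to the real flow of $ic(0)W^l\p_\xi$. \qed

\begin{lemma}\label{lem:pure}
If $t>0$, then $\g$ contains no pure field.
\end{lemma}
{\it Proof}. Let $v=cW^l\p_\xi\in\g$ be pure. By \eqref{eqn:tan}, $c$ is imaginary, so the flow of $v$ translates $\zeta=W^{-l}$ vertically. Work in the strip $|\Im l\xi|<\pi/2$, that is, in $\Re\zeta>0$. Moving $\zeta$ to the real axis and applying \eqref{eqn:max2}, we get
\[
l\Re Z\le\log\Re\zeta\quad\text{on }\K,
\]
with equality on the line $\{Z=0,\ \Re\zeta=1\}\subset\K$. For any binomial field in $\g$, the function $c_1\zeta^{-m/l}+c_2\zeta^{1-m'/l}$ is therefore imaginary on $\Re\zeta=1$. By reflection it is entire. Its exponents are less than $1$, and they are distinct if $c_1c_2\ne0$. Hence {\sl every binomial field in $\g$ is a real multiple of $v$}.

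So for each listed $g\ne\mathrm{id}$, the function $\log(g^*u/u)$ has order exactly $l$, and the change in $Z$ is $o(|u_n|^l)$. The nonzero form $\omega$ has only simple poles, so it has a nonzero period on some generator. Thus $l\ge j$ and $A_n=o(|u_n|^l)$. If $l>j$, then $\alpha$ has no periods on the components, and the cycle in Lemma \ref{lem:res}(i) gives a pure field with exponent $j$. This is excluded, so $l=j$ and $t=\infty$.

The period of $\alpha$ on a generator is now imaginary, and it vanishes only if the holonomy is the identity. For a commutator $g$, the function $\log(g^*u/u)$ has order greater than $j$, so $g=\mathrm{id}$. Since $j<k$, the coefficient of $u^{k+j}$ in the $z$-component of the commutator of $\gamma$ and $\gamma'$ is
\[
\pm k\Bigl(\int_\gamma\alpha\int_{\gamma'}\omega-\int_{\gamma'}\alpha\int_\gamma\omega\Bigr).
\]
On each component, the periods of $\omega$ are therefore a fixed multiple of those of $\alpha$.

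Let $C$ be a component on which $\omega\ne0$. The periods of $\omega$ lie on a real line, so $\omega$ is not holomorphic. The residues of $\alpha$ on $C$ are real, have sum zero, and are nonzero exactly at the poles of $\omega$. Choose a pole at which the residue of $\alpha$ is negative. It is not a bound saddle-node, since $\omega$ has a pole there. It is not a free one, by Lemma \ref{lem:sn}(i). So it is a node, and $\omega\ne0$ on the next component.

Continuing, we find a closed path of nodes with all $\alpha_e<0$. By \eqref{eqn:cross} it gives $W^j\p_\xi\in\g$, contrary to \eqref{eqn:tan}. \qed

\begin{lemma}\label{lem:sign}
Suppose that $t>0$, that $B_n=O(h_nA_n)$, and that $\alpha$ has no residues at the nodes. Then $\Im\int_{\tS}\alpha\wedge\omega\ge0$.
\end{lemma}
{\it Proof}. All saddle-nodes are free, by Lemmas \ref{lem:sn}(ii) and \ref{lem:pure}. By the choice of the origin, the residues of $\alpha$ at the nodes vanish for all $z$. Since $(A_n+B_n)|u_n|^{j+1}=o(A_nB_n)$, Lemma \ref{lem:res}(ii) gives
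\[
\sum_p\Theta_n=A_nB_n\Bigl(\frac{k}{2\pi i}\int_{\tS}\alpha\wedge\omega+o(1)\Bigr).
\]
By Lemma \ref{lem:sn}(i), each term on the left is $o(A_nB_n)$ or has positive real part. \qed

In the last two lemmas we write $v(c_1,c_2)=c_1W^k\p_Z+c_2W^j\p_\xi$.

\begin{lemma}\label{lem:inf}
The case $t=\infty$ does not occur.
\end{lemma}
{\it Proof}. By \eqref{eqn:loop} and Lemma \ref{lem:pure}, $\alpha=d\psi_C$ on each component. Orient the nodes, and put $\psi_e=\psi_C(e)-\psi_{C'}(e)$ for a node $e$ from $C$ to $C'$. The period of $\alpha$ on a cycle $\sum n_ee$ of the dual graph is $\sum n_e\psi_e$. By Lemma \ref{lem:res}(i), one such period is nonzero. That cycle must not give a pure field, so some $\omega_e$ is nonzero and
\[
t'=\lim B_n/(h_nA_n)<\infty.
\]

A small loop about a node changes $\xi$ by $O(B_n|u_n|)=o(A_n)$. So $v(i\omega_e,0)\in\g$, and $\omega_e$ is real by \eqref{eqn:tan}. At a saddle-node we have $S_p=O(u)$, so Lemma \ref{lem:sn}(i) shows that the residue of $\omega$ there is nonnegative. These residues have sum zero, so they all vanish. Thus $\sum\omega_ee$ is a real cycle of the dual graph.

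By \eqref{eqn:loop} and \eqref{eqn:cross}, $v(-\sum n_e\omega_e,\ t'\sum n_e\psi_e)$ lies in $\g$ for every integral cycle, and hence for every real one. Taking $n_e=\omega_e$ and applying \eqref{eqn:tan}, we get
\[
t'\Re\sum_e\omega_e\psi_e=\sum_e\omega_e^2>0.
\]
Stokes' theorem gives $\int_{\tS}\alpha\wedge\omega=-2\pi i\sum\omega_e\psi_e$. Its imaginary part is negative, contrary to Lemma \ref{lem:sign}. \qed

\begin{lemma}\label{lem:fin}
The case $t<\infty$ does not occur.
\end{lemma}
{\it Proof}. We first observe that
\begin{equation}\label{eqn:line}
\text{if $v=v(c_1,tc_2)$ and $iv$ both lie in $\g$, then $v=0$.}
\end{equation}
Indeed, the complex orbit of $v$ through $0$ then lies in $\K$, so $Z+\theta\xi$ is constant on it by \eqref{eqn:max2}. This means that $c_1W^k+\theta tc_2W^j=0$ along the orbit. If $tc_2\ne0$, then $\theta=1$, $j<k$ and $W$ is nonconstant, which is impossible. So $tc_2=0$ and $c_1=0$.

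At a free saddle-node, Lemma \ref{lem:sn}(i) shows that $\omega+t\alpha$ has positive residue unless both $\omega$ and $t\alpha$ are regular there. Bound saddle-nodes occur only if $t=0$, and $\omega$ is regular at them. The residues of $\omega+t\alpha$ at the saddle-nodes have sum zero. Hence $\omega$ and $t\alpha$ are regular at all saddle-nodes.

The vectors $r_e=(\omega_e,t\alpha_e)$ therefore form a $\C^2$-valued cycle of the dual graph. Small loops give $v(ir_e)\in\g$. By \eqref{eqn:cross}, $v(\sum n_er_e)\in\g$ for every real cycle $(n_e)$. If a real linear form $\phi$ kills all these sums, the choice $n_e=\phi(r_e)$ shows that it kills each $r_e$. So $r_e$ lies in their real span, and $v(r_e)\in\g$. By \eqref{eqn:line}, every $r_e$ is zero.

Now $\omega$ is holomorphic and $t\alpha$ is smooth on every component. Put
\[
\mathcal A=\int_{\tS}\Re\omega\wedge\Im\omega>0.
\]
By Poincar\'e duality there are real combinations $\gamma_1,\gamma_2$ of loops in the components such that, for all smooth closed forms $\vartheta$,
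\[
\mathcal A\int_{\gamma_1}\vartheta=\int_{\tS}\vartheta\wedge\Im\omega,\qquad
\mathcal A\int_{\gamma_2}\vartheta=-\int_{\tS}\vartheta\wedge\Re\omega.
\]
The periods of $\omega$ on them are $1$ and $i$. Let $\beta_1,\beta_2$ be the periods of $t\alpha$. Then $v_1=v(1,\beta_1)$ and $v_2=v(i,\beta_2)$ lie in $\g$, and
\[
t\int_{\tS}\alpha\wedge\omega=\mathcal A\,Q,\qquad Q=i\beta_1-\beta_2.
\]
By \eqref{eqn:tan} we have $t>0$, $\Re\beta_1=-1$ and $\Re\beta_2=0$. Moreover $Q\ne0$, since otherwise $v_2=iv_1$, contrary to \eqref{eqn:line}. The brackets
\[
[v_1,v_2]=kQ\,W^{k+j}\p_Z,\qquad [v_2,[v_1,v_2]]=k(k+j)\beta_2Q\,W^{k+2j}\p_Z
\]
also lie in $\g$. By \eqref{eqn:tan}, both $Q$ and $\beta_2Q$ are imaginary. As $\beta_2$ is imaginary too, it must vanish. Then $\Im Q=\Re\beta_1=-1$, contrary to Lemma \ref{lem:sign}. \qed

Lemmas \ref{lem:inf} and \ref{lem:fin} leave no possible value for $t$. So $\Z=\Delta$, and Theorem \ref{thm4} is proved.

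\medskip
Theorem \ref{thm1} can be read as a transcendence criterion. If one component of the Riemann surface of a germ $\varphi$ over one disc has non-dense image, then $\varphi,\varphi',\varphi''$ are algebraically independent over $\M$. We do not know whether solutions of second-order equations have the stronger Gross property, that is, whether they can be continued along almost every ray. Eremenko \cite{Eremenko} raised the corresponding question for implicit functions.

\end{document}
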